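\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem*{dfn}{Definition}

\DeclareMathOperator{\E}{\mathbb{E}}
\DeclareMathOperator{\Prob}{Pr}
\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\numberwithin{equation}{section}

\begin{document}
\title{Geometric progressions of shifted primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $h$ be a nonzero integer. We prove that the numbers $p-h$, with $p$ prime, contain arbitrarily long geometric progressions. This follows from a general theorem: in a large admissible family of linear forms of moderate height, indexed in any way, many arithmetic progressions of indices give forms that are simultaneously prime. We also deduce that (1) the shifted primes contain arbitrarily large arrays whose rows are arithmetic progressions and whose columns are geometric progressions, (2) for every homogeneous system of multiplicative equations, the solutions in shifted primes are Zariski dense among the positive real solutions, (3) the shifted primes contain arbitrarily long harmonic progressions.
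\end{abstract}

\maketitle

\section{Introduction}

Green and Tao \cite{GT} proved that there are arithmetic progressions of primes of every length. Three distinct primes are never in geometric progression, but this obstruction disappears after a shift. Fix an integer $h\ne0$. Are there, for each $k$, integers $m\ge1$ and $r\ge2$ such that
\begin{equation}\label{eq1.1}
 m+h,\quad mr+h,\quad mr^2+h,\quad\ldots,\quad mr^{k-1}+h
\end{equation}
are all prime? Dickson's conjecture predicts that any $r$ coprime to $h$ will serve. For $r=2$ and $h=\pm1$, the primes \eqref{eq1.1} form a Cunningham chain.

As far as we know, it has been open even for $k=3$ whether there are infinitely many such pairs $m,r$. That case asks for prime points on the quadric cone
\begin{equation}\label{eq1.2}
 (p_1-h)(p_3-h)=(p_2-h)^2 .
\end{equation}
On each line of the cone we have three linear forms in one variable, a system to which the theory of linear equations in primes \cite{GTlin} does not apply. The polynomial progressions of Tao and Ziegler \cite{TZ} have the shape $m+P_j(r)$, in which the coefficient of $m$ does not vary. For fixed $r$ coprime to $h$, the Maynard--Tao method \cite{may,may2} gives infinitely many $m$ for which $\gg\log K$ of the numbers $mr^j+h$ $(j\le K)$ are prime, but so thin a set of exponents need not contain a progression. Nor can the question be settled by a theorem about dense subsets of the primes: a positive proportion of primes have $p-1$ squarefree \cite{mir}, and no three distinct squarefree numbers are in geometric progression.

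We shall answer the question affirmatively for every $k$ and $h$. The ratio $r$ is produced by the argument, and the corresponding problem for a prescribed ratio remains open.

Our main theorem concerns general families of linear forms. Throughout, $X$ is large, $\mc L=\log X$, and $[M]=\{1,\ldots,M\}$. The letter $p$ always denotes a prime.

\begin{dfn}
(i) A family of forms $L_e(n)=a_en+b_e$, with integer coefficients and $a_e\ge1$, is \emph{admissible} if for each prime $p$ there is an $n$ such that $p$ divides none of the $L_e(n)$. In particular, $(a_e,b_e)=1$ for every $e$.

(ii) A \emph{$k$-grid} in $[M]^D$ is a set $P_1\times\cdots\times P_D$, where each $P_i\subset[M]$ is an arithmetic progression of $k$ distinct terms. There are at most $M^{2D}$ such grids.
\end{dfn}

\begin{thm}\label{thm1}
Let $k\ge3$, $D\ge1$, $s\ge1$ be integers and let $0<\delta\le1$. There are an integer $A=A(k,D)$ and a number $c=c(k,D,s,\delta)>0$ such that the following holds for $X>X_0(k,D,s,\delta)$, with a certain prime $p_0>\log\log\mc L$ that depends only on $X$.

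Let $M\ge\mc L^A$ be an integer, and let $\mc E\subset[M]^D$ with $|\mc E|\ge\delta M^D$. Let $L_e(n)=a_en+b_e$ $(e\in\mc E)$ be an admissible family of distinct forms such that
\begin{equation}\label{eq1.3}
 \max(a_e,|b_e|)\le\exp(\mc L^{1/4}),\qquad p_0\nmid a_e\qquad(e\in\mc E).
\end{equation}
Colour the primes with $s$ colours. Then at least $cM^{2D}$ of the $k$-grids $\Gamma\subset\mc E$ satisfy
\begin{equation}\label{eq1.4}
 \#\{n\in(X,2X]:\text{the $L_e(n)$, $e\in\Gamma$, are primes of one colour}\}
 \ge X\exp(-2\mc L^{1/3}).
\end{equation}
\end{thm}

No relation is assumed between the index $e$ and the coefficients of $L_e$. Each of the next three theorems comes from a particular way of indexing the forms.

\begin{thm}\label{thm2}
For each $k\ge3$ there is an integer $t=t(k)$ with the following property. Let $h\ne0$, let $S$ be any set of $t$ primes not dividing $h$, and colour the primes with finitely many colours. For every sufficiently large $x$, there is an integer $r\ge2$, composed of primes in $S$, such that for at least
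\[x\exp\bigl(-3(\log x)^{1/3}\bigr)\]
positive integers $m$, the numbers \eqref{eq1.1} are primes of one colour not exceeding $x$.
\end{thm}

\begin{thm}\label{thm3}
Let $h\ne0$.
\begin{enumerate}
\item[(a)] Let $k\ge3$ and $D\ge1$. The points $(a,d,r_1,\ldots,r_D)\in\mb N^{D+2}$ for which all the numbers
\begin{equation}\label{eq1.5}
 (a+id)\,r_1^{j_1}\cdots r_D^{j_D}+h\qquad(0\le i,j_1,\ldots,j_D<k)
\end{equation}
are prime form a Zariski dense subset of affine $(D+2)$-space.
\item[(b)] Let $(c_{ij})$ be an integer matrix with $J$ columns, each of whose rows has sum zero. Consider the solutions, with every $z_j>h$, of the system
\begin{equation}\label{eq1.6}
 \prod_{j=1}^J(z_j-h)^{c_{ij}}=1\qquad\text{for all }i.
\end{equation}
A polynomial that vanishes at all the solutions in primes vanishes at all the real solutions.
\end{enumerate}
\end{thm}

In particular, the prime points are Zariski dense on the surface \eqref{eq1.2}.

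\begin{thm}\label{thm4}
Let $h$ and $\ell$ be nonzero integers and let $k\ge3$. There are infinitely many sets of $k$ primes $p>h$ for which the numbers $(p-h)^{1/\ell}$ form an arithmetic progression.
\end{thm}

The case $\ell=1$ is the Green--Tao theorem, and $\ell=-1$ gives harmonic progressions.

The deep input to the proof is the relative Szemer\'edi theorem of Green and Tao, in the form due to Conlon, Fox and Zhao \cite{CFZ}. We apply it, for a typical fixed $n$, to the set of \emph{indices} $e$ for which $L_e(n)$ is prime. The closest earlier work is that of Tao and Ziegler \cite{TZnarrow} and of Shao \cite{shao} on narrow progressions. There too a sieve majorant is shown to be pseudorandom at a polylogarithmic scale by averaging over a much longer variable, in their case for translates of a single form. Primes $nu+1$, with $u$ composed of a fixed set of primes, were studied by Erd\H os and Odlyzko \cite{EO}, who found at least one such prime for a positive proportion of $n$. The passage between geometric progressions and progressions of exponents is classical (see Rankin \cite{ran}), and mixed arithmetic and geometric configurations were studied in multiplicatively large sets by Bergelson \cite{ber}.

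\section{Lemmas for the proof of Theorem \ref{thm1}}

Write $\mb Z_N=\mb Z/N\mb Z$. For $1\le j\le k$ and $\omega\in\{0,1\}^{[k]\setminus\{j\}}$, define a linear form in the $2k$ variables $x_i^{(0)},x_i^{(1)}$ by
\[\psi_{j,\omega}(\mathbf x)=\sum_{i\ne j}(i-j)\,x_i^{(\omega_i)}.\]
There are $k2^{k-1}$ of these forms. For a set $\mc J$ of them and $\nu:\mb Z_N\to[0,\infty)$, put
\[T_{\mc J}(\nu)=N^{-2k}\sum_{\mathbf x\in\mb Z_N^{2k}}\ \prod_{\psi\in\mc J}\nu(\psi(\mathbf x)).\]

\begin{lem}\label{lem1}
Given $k\ge3$ and $\delta>0$, there are $\eta>0$ and $c_0>0$ with the following property. Let $N>1/\eta$ be prime and let $0\le f\le\nu$ be functions on $\mb Z_N$. If $\sum_x f(x)\ge\delta N$ and $|T_{\mc J}(\nu)-1|\le\eta$ for every $\mc J$, then
\[\sum_{x,d\in\mb Z_N}f(x)f(x+d)\cdots f(x+(k-1)d)\ge c_0N^2.\]
\end{lem}

\begin{proof}
This is the relative Szemer\'edi theorem of \cite[Theorem 2.4]{CFZ}. It is stated there for sequences of functions with $T_{\mc J}(\nu)=1+o(1)$ as $N\to\infty$. The present form follows on considering a sequence of counterexamples with $\eta\to0$.
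\end{proof}

We need a version of this for random variables indexed by a box. The hypotheses of the next lemma do not involve the additive structure of the box.

\begin{lem}\label{lem2}
Let $k\ge3$, $D\ge1$, $\delta>0$, and put $K=2^kk^D$. There are $\e>0$ and $c>0$, depending only on $k,D,\delta$, with the following property. Let $M\ge1/\e$, and let $0\le f_e\le\nu_e$ $(e\in[M]^D)$ be random variables on a finite probability space $\Omega$. Suppose that
\begin{equation}\label{eq2.1}
 \sum_e\E f_e\ge\delta M^D,
\end{equation}
and that, for $1\le m\le K$,
\begin{align}
 |\E[\nu_{e_1}\cdots\nu_{e_m}]-1|&\le\e&&\text{for distinct }e_1,\ldots,e_m,\label{eq2.2}\\
 \E[\nu_{e_1}\cdots\nu_{e_m}]&\le\e M&&\text{for arbitrary }e_1,\ldots,e_m.\label{eq2.3}
\end{align}
Then $\E\prod_{e\in\Gamma}f_e\ge c$ for at least $cM^{2D}$ of the $k$-grids $\Gamma\subset[M]^D$.
\end{lem}

\begin{proof}
It is enough to prove that
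\begin{equation}\label{eq2.4}
 \sum_\Gamma\E\prod_{e\in\Gamma}f_e\ge c'M^{2D}
\end{equation}
with $c'=c'(k,D,\delta)>0$. Indeed, the sum has at most $M^{2D}$ terms, each at most $2$ by \eqref{eq2.2}. Hence \eqref{eq2.4} implies that at least $c'M^{2D}/4$ of the terms are at least $c'/2$.

Suppose first that $D=1$. Implied constants in this proof depend only on $k$. Choose a prime $N\in(2M,4M]$ and regard $[M]$ as a subset of $\mb Z_N$. Define random functions on $\mb Z_N$ by $f(e)=f_e$, $\nu(e)=\nu_e$ for $e\in[M]$, and $f(e)=0$, $\nu(e)=1$ otherwise.

We may assume that $N>k$. The forms $\psi_{j,\omega}$ are then nonzero modulo $N$, and they are distinct because they involve different sets of variables. So the values $\psi(\mathbf x)$ $(\psi\in\mc J)$ are distinct for all but a proportion $O(1/N)$ of the points $\mathbf x$. We apply \eqref{eq2.2} when these values are distinct and \eqref{eq2.3} when they are not. Since $1\le\e M<\e N$, this gives
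\[\E T_{\mc J}(\nu)=1+O(\e).\]
The square $T_{\mc J}(\nu)^2$ is an average of the same kind over two independent points $\mathbf x,\mathbf x'$. It involves at most $k2^k=K$ distinct forms, so that $\E[T_{\mc J}(\nu)^2]=1+O(\e)$ as well. Thus $\E[(T_{\mc J}(\nu)-1)^2]\ll\e$. Let $\mc B$ be the event that $|T_{\mc J}(\nu)-1|>\e^{1/4}$ for some $\mc J$. Chebyshev's inequality gives $\Prob(\mc B)\ll\e^{1/2}$.

Let $\bar f$ and $\bar\nu$ be the means of $f$ and $\nu$ over $\mb Z_N$. Then $\bar f\le\bar\nu$, and $\bar\nu=T_{\mc J}(\nu)$ when $\mc J$ consists of one form. We discard the rare event $\mc B$ by Cauchy's inequality, as is done for sieve weights in \cite[Section 2]{BP}:
\[\E[1_{\mc B}\,\bar f]\le\Prob(\mc B)^{1/2}\,\E[\bar\nu^2]^{1/2}\ll\e^{1/4}.\]
Now $\E\bar f\ge\delta/4$ by \eqref{eq2.1}, and $\bar f\le2$ outside $\mc B$. If $\e$ is small enough, it follows that with probability at least $\delta/20$ the event $\mc B$ fails and $\bar f\ge\delta/8$. Whenever this happens, Lemma \ref{lem1} applies with $\delta/8$ in place of $\delta$. Therefore
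\begin{equation}\label{eq2.5}
 \E\sum_{x,d\in\mb Z_N}f(x)f(x+d)\cdots f(x+(k-1)d)\ge\frac{\delta c_0N^2}{20}\ge\frac{\delta c_0M^2}{5}.
\end{equation}
By \eqref{eq2.3}, the terms with $d=0$ contribute at most $\e M^2$. In any other nonzero term, the points $x+jd$ have distinct representatives in $[M]$. The second differences of these representatives are divisible by $N$ and smaller than $2M$ in absolute value, so they vanish. The representatives thus form a $k$-term progression in $[M]$, and each such progression arises twice. For small $\e$, we obtain \eqref{eq2.4} from \eqref{eq2.5}.

Now let $D\ge2$ and argue by induction. Write the indices as $(e,e')$ with $e\in[M]$ and $e'\in[M]^{D-1}$, and let $\mc P$ be the set of $k$-term progressions in $[M]$. Choosing $e'$ uniformly at random, we may regard $f_{(e,e')}$ and $\nu_{(e,e')}$ as random variables on $\Omega\times[M]^{D-1}$ indexed by $e$. They satisfy the hypotheses of the one-dimensional case, and so
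\begin{equation}\label{eq2.6}
 M^{-(D-1)}\sum_{e'}\sum_{P\in\mc P}\E\prod_{e\in P}f_{(e,e')}\ge c_1M^2,
\end{equation}
where $c_1=c'(k,1,\delta)$. Next choose $P\in\mc P$ uniformly at random, and define on $\Omega\times\mc P$ the variables
\[f'_{e'}=\prod_{e\in P}f_{(e,e')},\qquad \nu'_{e'}=\prod_{e\in P}\nu_{(e,e')}.\]
Since $|\mc P|\le M^2$, inequality \eqref{eq2.6} shows that these satisfy \eqref{eq2.1} with $D-1$ and $c_1$ in place of $D$ and $\delta$. For fixed $P$, a product of $m\le2^kk^{D-1}$ of the $\nu'_{e'}$ is a product of $km\le K$ of the original variables, and their indices are distinct if the $e'$ are distinct. So \eqref{eq2.2} and \eqref{eq2.3} are inherited. For small $\e$, the inductive hypothesis now gives
\[|\mc P|^{-1}\sum_\Gamma\E\prod_{e\in\Gamma}f_e\ge c'(k,D-1,c_1)M^{2D-2},\]
the sum being over all $k$-grids in $[M]^D$. As $|\mc P|\gg M^2$, this proves \eqref{eq2.4}.
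\end{proof}

Let $\vartheta(x;q,a)$ be the sum of $\log p$ over the primes $p\le x$ with $p\equiv a\pmod q$.

\begin{lem}\label{lem3}
There is an absolute constant $c_2>0$ such that, for each large $X$, there is a prime $p_0>\log\log\mc L$ for which
\[\vartheta(x;q,a)=\frac{x}{\phi(q)}+O\bigl(x\exp(-c_2\mc L^{1/2})\bigr)\]
whenever $X/2\le x\le X^2$, $q\le\exp(2\mc L^{1/3})$, $p_0\nmid q$ and $(a,q)=1$.
\end{lem}

\begin{proof}
We use the classical results in \cite[Chapters 14 and 20]{dav}. By the Landau--Page theorem, for a suitable absolute $c_3>0$, at most one primitive real character of conductor $q_1\le\exp(\mc L^{1/2})$ has an $L$-function with a real zero $\beta>1-c_3\mc L^{-1/2}$. The asserted estimate is the prime number theorem for progressions whose modulus is not a multiple of $q_1$.

If there is no such character, take any prime $p_0>\mc L$. Otherwise the bound $1-\beta\gg q_1^{-1/2}(\log q_1)^{-2}$ gives $q_1\gg\mc L^{1/2}$. Since $q_1$ is squarefree apart from a factor at most $4$, its greatest prime factor is $\gg\log\mc L$. We take $p_0$ to be this prime.
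\end{proof}

\section{Proof of Theorem \ref{thm1}}

Take $p_0$ from Lemma \ref{lem3}, and put
\[K=2^kk^D,\qquad A=5^K,\qquad R=X^{1/(8K)},\qquad w=\mc L^{1/3},\qquad W=\prod_{p\le w,\ p\ne p_0}p.\]
Thus $W\le\exp(1.1w)$. In this section, implied constants and terms $o(1)$ (as $X\to\infty$) depend only on $k$ and $D$. In particular, they are uniform in $M$ and in the forms.

By admissibility and the Chinese remainder theorem, there is an integer $n_0$ with
\begin{equation}\label{eq3.1}
 (L_e(n_0),W)=1\qquad(e\in\mc E).
\end{equation}
Let $\Omega$ be the set of $n\in(X,2X]$ with $n\equiv n_0\pmod W$, equipped with the uniform probability measure.

Fix a smooth function $F:\mb R\to[0,1]$, supported in $[-1,1]$, with $F(0)=1$. Let
\[I=\int_0^1F'(t)^2\,dt,\qquad B=\frac{\phi(W)}W\log R,\qquad
 \lambda(v)=\sum_{d\mid v}\mu(d)F\Bigl(\frac{\log d}{\log R}\Bigr).\]
We define random variables on $\Omega$ by
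\[\nu_e=\frac BI\,\lambda(L_e(n))^2\quad(e\in\mc E),\qquad \nu_e=1\quad(e\in[M]^D\setminus\mc E).\]

The next lemma is a correlation estimate of Goldston--Y\i ld\i r\i m type. We follow the method of \cite[Appendix D]{GTlin}, and give the details because our coefficients grow with $X$.

\begin{lem}\label{lem4}
Let $1\le m\le K$ and $e_1,\ldots,e_m\in\mc E$. Then
\begin{equation}\label{eq3.2}
 \E[\nu_{e_1}\cdots\nu_{e_m}]\ll\mc L^{4^K+K}.
\end{equation}
If the $e_j$ are distinct, then
\begin{equation}\label{eq3.3}
 \E[\nu_{e_1}\cdots\nu_{e_m}]=1+o(1).
\end{equation}
\end{lem}

\begin{proof}
Write $L_j(n)=a_jn+b_j$ for $L_{e_j}(n)$. Let $d_1,d_1',\ldots,d_m,d_m'$ be squarefree, with least common multiple $q$, and consider the conditions
\begin{equation}\label{eq3.4}
 d_j\mid L_j(n),\qquad d_j'\mid L_j(n)\qquad(1\le j\le m)
\end{equation}
on integers $n\equiv n_0\pmod W$. By \eqref{eq3.1}, they are insoluble unless $(q,W)=1$. Each form has at most one root modulo any prime, since $(a_j,b_j)=1$. So if the conditions are soluble, they define a single class modulo $q$. Put $\rho(\mathbf d,\mathbf d')=1/q$ in the soluble case and $\rho(\mathbf d,\mathbf d')=0$ otherwise. The function $\rho$ is multiplicative, and \eqref{eq3.4} has probability $\rho(\mathbf d,\mathbf d')+O(W/X)$. Only divisors up to $R$ occur in $\lambda$, and $R^{2m}\le X^{1/4}$. Hence
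\begin{equation}\label{eq3.5}
 \E\prod_{j=1}^m\lambda(L_j(n))^2=\Sigma+O(X^{-1/2}),
\end{equation}
where
\[\Sigma=\sum_{\mathbf d,\mathbf d'}\rho(\mathbf d,\mathbf d')\prod_{j=1}^m\mu(d_j)\mu(d_j')
 F\Bigl(\frac{\log d_j}{\log R}\Bigr)F\Bigl(\frac{\log d_j'}{\log R}\Bigr).\]
We have $|\Sigma|\le\prod_{p\le R}(1+4^m/p)\ll\mc L^{4^K}$. Since $B\le\mc L$, this proves \eqref{eq3.2}.

Now let the $e_j$ be distinct. Distinct forms with coprime coefficients and positive leading coefficient are not proportional. Therefore
\[\Delta=\prod_ja_j\prod_{j<j'}|a_jb_{j'}-a_{j'}b_j|\]
is a positive integer, and $\log\Delta\ll\mc L^{1/4}$ by \eqref{eq1.3}. It follows that
\begin{equation}\label{eq3.6}
 \sum_{p\mid\Delta,\ p\nmid W}\frac1p+\sum_{p\nmid W}\frac1{p^2}\ll\frac1{p_0}+\frac{\mc L^{1/4}}w=o(1).
\end{equation}

Fourier inversion, applied to $\exp(t)F(t)$, gives a rapidly decreasing function $g$ with
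\begin{equation}\label{eq3.7}
 F(t)=\int_{\mb R}g(\xi)\exp(-(1+i\xi)t)\,d\xi .
\end{equation}
Write $z_j=(1+i\xi_j)/\log R$ and $z_j'=(1+i\xi_j')/\log R$. On inserting \eqref{eq3.7} into $\Sigma$ we obtain
\begin{equation}\label{eq3.8}
 \Sigma=\int_{\mb R^{2m}}\Bigl(\prod_{p\nmid W}E_p\Bigr)\prod_{j=1}^mg(\xi_j)g(\xi_j')\,d\xi_j\,d\xi_j',
\end{equation}
where
\[E_p=\sum_{\mathbf d,\mathbf d'\in\{1,p\}^m}\rho(\mathbf d,\mathbf d')\prod_{j=1}^m\mu(d_j)\mu(d_j')\,d_j^{-z_j}(d_j')^{-z_j'}.\]
The series giving the Euler product converges absolutely, the sum of the absolute values of its terms being at most $\prod_p(1+4^mp^{-1-1/\log R})\ll\mc L^{4^K}$. This justifies \eqref{eq3.8}. It also allows us to restrict the integral to $|\xi_j|,|\xi_j'|\le\mc L^{1/4}$, with an error $O(\mc L^{-K-1})$.

If $p\nmid W\Delta$, each $L_j$ has exactly one root modulo $p$, and these roots are distinct. In this case
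\[E_p=1-\frac1p\sum_{j=1}^m\bigl(p^{-z_j}+p^{-z_j'}-p^{-z_j-z_j'}\bigr)=E_p^*\bigl(1+O(p^{-2})\bigr),\]
where
\[E_p^*=\prod_{j=1}^m\frac{(1-p^{-1-z_j})(1-p^{-1-z_j'})}{1-p^{-1-z_j-z_j'}}.\]
If $p\mid\Delta$ and $p\nmid W$, both $E_p$ and $E_p^*$ are $1+O(1/p)$. By \eqref{eq3.6}, we conclude that $\prod_{p\nmid W}E_p=(1+o(1))\prod_{p\nmid W}E_p^*$.

For $\operatorname{Re}z>0$ and $z\ll\mc L^{-3/4}$, we have $|z|\sum_{p\le w}(\log p)/p=o(1)$, and so
\[\prod_{p\nmid W}(1-p^{-1-z})=\frac1{\zeta(1+z)}\prod_{p\mid W}(1-p^{-1-z})^{-1}=(1+o(1))\frac{Wz}{\phi(W)}.\]
Thus, uniformly in the restricted range of integration,
\[\prod_{p\nmid W}E_p=(1+o(1))B^{-m}\prod_{j=1}^m\frac{(1+i\xi_j)(1+i\xi_j')}{2+i\xi_j+i\xi_j'}.\]
By the rapid decay of $g$, the term $o(1)$ contributes $o(B^{-m})$ to \eqref{eq3.8}, and the range of integration can be restored with the same error. Finally, differentiating \eqref{eq3.7}, squaring, and integrating over $t>0$, we find that
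\[\int_{\mb R^2}g(\xi)g(\xi')\frac{(1+i\xi)(1+i\xi')}{2+i\xi+i\xi'}\,d\xi\,d\xi'=\int_0^\infty F'(t)^2\,dt=I.\]
So $\Sigma=(1+o(1))(I/B)^m$, and \eqref{eq3.3} follows from \eqref{eq3.5}.
\end{proof}

We next bound from below the probability that a single form is prime. Let $e\in\mc E$. As $n$ runs over $\Omega$, the value $L_e(n)$ runs over the integers in $(a_eX+b_e,\,2a_eX+b_e]$ that are congruent to $L_e(n_0)$ modulo $a_eW$. This class is reduced, by \eqref{eq3.1} and because $(a_e,b_e)=1$. By \eqref{eq1.3}, the modulus is at most $\exp(2\mc L^{1/3})$ and is not divisible by $p_0$, and $\log L_e(n)=(1+o(1))\mc L$. Lemma \ref{lem3} therefore gives
\begin{equation}\label{eq3.9}
 \Prob(L_e(n)\text{ is prime})=(1+o(1))\frac{a_eW}{\phi(a_eW)\mc L}\ge(1+o(1))\frac W{\phi(W)\mc L}.
\end{equation}

Given a colour, put $f_e=B/I$ if $e\in\mc E$ and $L_e(n)$ is a prime of that colour, and $f_e=0$ otherwise. A prime value of $L_e(n)$ exceeds $R$, so that $\lambda(L_e(n))=1$. Hence $0\le f_e\le\nu_e$. Summing \eqref{eq3.9} over $\mc E$, we see that the colour can be chosen so that
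\[\sum_e\E f_e\ge\delta'M^D,\qquad\text{where }\delta'=\frac{\delta}{10sKI}.\]

Let $\e$ and $c$ be given by Lemma \ref{lem2} for $k,D,\delta'$. For large $X$, conditions \eqref{eq2.2} and \eqref{eq2.3} follow from Lemma \ref{lem4}, because $\nu_e=1$ outside $\mc E$ and $M\ge\mc L^A$ with $A>4^K+K$. Consequently $\E\prod_{e\in\Gamma}f_e\ge c$ for at least $cM^{2D}$ grids $\Gamma$. Each of these grids lies in $\mc E$. For each of them, the number of $n\in\Omega$ making every $L_e(n)$ $(e\in\Gamma)$ a prime of the chosen colour is at least
\[c\,(I/B)^{k^D}|\Omega|\ge X\exp(-2\mc L^{1/3})\]
when $X$ is large. This proves Theorem \ref{thm1}. \hfill$\Box$

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}

In all our applications the forms are
\begin{equation}\label{eq4.1}
 L_e(n)=a_en+h,\qquad\text{with }(a_e,h)=1.
\end{equation}
Such a family is admissible: take $n=0$ if $p\nmid h$, and $n=1$ if $p\mid h$.

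The choice $a_e=2^e$ would turn arithmetic progressions into geometric ones, but it grows far too quickly for \eqref{eq1.3}. We reduce the height by distributing the digits of $e$ among the exponents of several primes.

Fix $t\ge1$ and put
\[Y=\lfloor\mc L^{1/10}\rfloor,\qquad M=(2Y)^t\ge\mc L^{t/10}.\]
Let $\mc E_0\subset[M]$ consist of the integers
\[e=1+\sum_{i=1}^t\alpha_i(2Y)^{i-1}\qquad(0\le\alpha_1,\ldots,\alpha_t<Y),\]
so that $|\mc E_0|=2^{-t}M$. For a fixed set $S=\{q_1,\ldots,q_t\}$ of $t$ primes, define
\[u_S(e)=\prod_{i=1}^tq_i^{\alpha_i+Y\alpha_1}\qquad(e\in\mc E_0).\]

\begin{lem}\label{lem5}
The map $u_S$ is injective, and $\log u_S(e)\ll_S\mc L^{1/5}$. With at most $M^2/Y$ exceptions, each $k$-term arithmetic progression in $\mc E_0$ is mapped by $u_S$ onto a set $\{u,ur,\ldots,ur^{k-1}\}$, where $r\ge2$ is an integer composed of primes in $S$.
\end{lem}

\begin{proof}
The exponent of $q_1$ determines $\alpha_1$, and the other exponents then determine the remaining digits. Every exponent is at most $Y^2$. This proves the first sentence.

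Suppose that $e+e''=2e'$ with $e,e',e''\in\mc E_0$. A sum of two digits is less than $2Y$, so no carrying occurs, and the same relation holds between the digit vectors. The digit vectors of a progression in $\mc E_0$ therefore form a progression in $\mb Z^t$. Call its common difference $(\beta_1,\ldots,\beta_t)$, and note that $|\beta_i|<Y$.

A progression is determined by its first two terms, so at most $Y^{2t-1}\le M^2/Y$ progressions have $\beta_1=0$. For any other we may suppose, reversing the order of the terms if necessary, that $\beta_1\ge1$. Its image is then a geometric progression with ratio $r=\prod_iq_i^{\beta_i+Y\beta_1}$, and every exponent here is positive.
\end{proof}

For Theorem \ref{thm2}, take $t=10A(k,1)$ and $X=x\exp(-2(\log x)^{1/4})$. We apply Theorem \ref{thm1} with $D=1$, $\mc E=\mc E_0$, $\delta=2^{-t}$, and the forms \eqref{eq4.1} with $a_e=u_S(e)$. For large $x$ we have $p_0\notin S$, so \eqref{eq1.3} holds by Lemma \ref{lem5}.

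At least $cM^2$ progressions in $\mc E_0$ satisfy \eqref{eq1.4}. Since $Y\to\infty$, one of them is not exceptional in the sense of Lemma \ref{lem5}. Let its image be $\{u,ur,\ldots,ur^{k-1}\}$. Then for at least
\[X\exp(-2\mc L^{1/3})\ge x\exp\bigl(-3(\log x)^{1/3}\bigr)\]
values of $n$, the numbers \eqref{eq1.1} with $m=nu$ are primes of one colour. They do not exceed $2X\exp(\mc L^{1/4})+|h|\le x$. This proves Theorem \ref{thm2}.

We turn to Theorem \ref{thm3}(a). Given a nonzero polynomial $Q(a,d,r_1,\ldots,r_D)$, we must find a point of $\mb N^{D+2}$ at which $Q\ne0$ and the numbers \eqref{eq1.5} are all prime. Implied constants may now depend on $k,D,h$ and $Q$.

Take $t=10A(k,D+1)$, and fix pairwise disjoint sets $S_1,\ldots,S_D$, each consisting of $t$ primes not dividing $h$. Let $\mc E_1$ be the set of $v\in[M]$ coprime to $hp_0$ and to every prime in $S_1\cup\cdots\cup S_D$. Since $p_0\to\infty$, we have $|\mc E_1|\gg M$. We apply Theorem \ref{thm1} in dimension $D+1$, with $\mc E=\mc E_1\times\mc E_0^D$ and the forms \eqref{eq4.1} given by
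\[a_{(v,e_1,\ldots,e_D)}=v\,u_{S_1}(e_1)\cdots u_{S_D}(e_D).\]
These coefficients are distinct, by unique factorization and Lemma \ref{lem5}, and they satisfy \eqref{eq1.3} for large $X$. Hence $\gg M^{2D+2}$ grids $P_0\times P_1\times\cdots\times P_D$ satisfy \eqref{eq1.4}.

We discard the $O(M^{2D+2}/Y)$ grids in which one of $P_1,\ldots,P_D$ is exceptional. For each remaining grid, let $v<v'$ be the two least terms of $P_0$, and let $u_j<u_j'$ be the two least terms of $u_{S_j}(P_j)$. These $2D+2$ numbers determine the grid, and each lies in a set of at most $M$ values.

Let $Q^*$ be a nonzero homogeneous component of $Q$ with respect to the two variables $a,d$. Then
\begin{equation}\label{eq4.2}
 (u_1\cdots u_D)^{\deg Q}\,Q^*\Bigl(v,\,v'-v,\,\frac{u_1'}{u_1},\ldots,\frac{u_D'}{u_D}\Bigr)
\end{equation}
is a nonzero polynomial of bounded degree in $v,v',u_1,u_1',\ldots,u_D,u_D'$. It therefore vanishes for only $O(M^{2D+1})$ of our grids. For large $X$ we can fix a remaining grid at which \eqref{eq4.2} is nonzero. Put
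\[U=u_1\cdots u_D,\qquad a=nUv,\qquad d=nU(v'-v),\qquad r_j=u_j'/u_j.\]
As a polynomial in $n$, the value $Q(a,d,r_1,\ldots,r_D)$ has a nonzero coefficient coming from $Q^*$. So it vanishes for at most $\deg Q$ of the integers $n$ counted in \eqref{eq1.4}. For any other of these $n$ we have $Q\ne0$, and the numbers \eqref{eq1.5} are exactly the prime values $L_e(n)$ on the grid. This proves (a).

For (b), let $V\subset\mb R^J$ be the kernel of $(c_{ij})$. It is a rational subspace containing $\mathbf 1=(1,\ldots,1)$. So it is spanned by $\mathbf 1$ and integer vectors $\gamma^{(1)},\ldots,\gamma^{(D)}$, for some $D\ge1$. After adding multiples of $\mathbf 1$, we may suppose that these vectors have nonnegative entries. On taking logarithms in \eqref{eq1.6}, we see that the real solutions with every $z_j>h$ are precisely the points
\begin{equation}\label{eq4.3}
 z_j=h+a\,r_1^{\gamma^{(1)}_j}\cdots r_D^{\gamma^{(D)}_j}\qquad(1\le j\le J)
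\end{equation}
with $a,r_1,\ldots,r_D>0$. Suppose that a polynomial vanishes at all the prime solutions, and substitute \eqref{eq4.3} into it. We obtain a polynomial in $a,r_1,\ldots,r_D$ that vanishes on the set in (a), provided $k$ exceeds every entry of the vectors $\gamma^{(i)}$. By (a) it vanishes identically, which proves (b). \hfill$\Box$

\section{Proof of Theorem \ref{thm4}}

Let $A=A(k,1)$, $M=\lceil\mc L^A\rceil$ and $y=\mc L^{1/5}$. Let $\mc E$ be the set of $e\in[M]$ that are coprime to $hp_0$ and have no prime factor exceeding $y$.

Since $\log M/\log y\to5A$, Dickman's theorem shows that, for each fixed $g\ge1$, the number of integers up to $M/g$ with no prime factor exceeding $y$ is $(\kappa+o(1))M/g$. Here $\kappa>0$ is the value of Dickman's function at $5A$. Inclusion and exclusion over the divisors $g$ of $h$ gives
\[|\mc E|\ge\Bigl(\kappa\,\frac{\phi(|h|)}{|h|}+o(1)\Bigr)M-\frac M{p_0}\gg_{k,h}M.\]

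Let $\Lambda$ be the least common multiple of the elements of $\mc E$. It is coprime to $hp_0$, and
\[\log\Lambda\le y\log M\ll_k\mc L^{1/5}\log\mc L.\]
In \eqref{eq4.1} we take
\[a_e=\begin{cases}e^{\ell}&\text{if }\ell>0,\\ (\Lambda/e)^{-\ell}&\text{if }\ell<0.\end{cases}\]
These are distinct positive integers coprime to $h$, and they satisfy \eqref{eq1.3} for large $X$.

Theorem \ref{thm1} provides a $k$-term progression $P\subset\mc E$ and an integer $n\in(X,2X]$ such that $p_e=a_en+h$ is prime for every $e\in P$. For $e\in P$, we have $(p_e-h)^{1/\ell}=n^{1/\ell}e$ if $\ell>0$, and $(p_e-h)^{1/\ell}=n^{1/\ell}e/\Lambda$ if $\ell<0$. In either case these $k$ numbers form an arithmetic progression. Since $p_e>X-|h|$ and $X$ may be arbitrarily large, Theorem \ref{thm4} follows. \hfill$\Box$

\end{document}
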